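# Existence of Non-Constant Ground States in a Disordered Vector Ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour ferromagnet on $\mathbb Z^d$ with spins in $\mathbb S^{n-1}$ and i.i.d. couplings bounded away from zero and infinity. For every $n\ge5$ and every $d$, we prove that non-constant ground states exist if and only if $d\ge\min(n,7)$, whatever the strength of the disorder. The disorder destroys translation invariance, so a defect imposed by boundary data could drift to infinity. We show that a hedgehog defect is tied to its far field, and use a fixed point argument to hold its core near the origin.

## 1. Introduction

A ground state of a ferromagnet is a configuration of spins on the infinite lattice whose energy cannot be lowered by changing finitely many spins. Constant configurations have this property. Any other ground state must carry a stable defect, such as a domain wall or a hedgehog. When the couplings are random, a defect can gain energy by moving towards weaker bonds, and it is a long-standing problem to decide in which dimensions non-constant ground states survive [5, 12, 19, 26].

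Here we solve this problem in every dimension for spins with at least five components. We are not aware of another short-range disordered ferromagnet for which the answer is known in all dimensions. Nor do we know of an earlier existence result in a fixed dimension that allows disorder of arbitrary strength.

Most previous work concerns Ising spins. In two dimensions the problem is equivalent to the existence of bigeodesics in first-passage percolation [19], and a proof that there are none appears in the recent preprint [21]. Wehr and Wasielak [26] exclude translation-covariant non-constant ground states in all dimensions. The closest existence result is that of Bassan, Gilboa and Peled [5], who construct non-constant ground states for $d\ge4$ when the law of the couplings is sufficiently concentrated.

For vector spins, ground states are lattice analogues of energy minimising harmonic maps. Garban and de Montgolfier [9] develop a regularity theory for such lattice maps, and homogenisation of sphere-valued energies is studied in [2, 4]. In the continuum, the hedgehog $x/|x|$ is minimising as a map into $\mathbb S^{d-1}$ [7, 16], and as a map into larger spheres when $d\ge7$ [13]. Conversely, for $n\ge4$, minimisers into $\mathbb S^{n-1}$ are smooth in dimensions below $\min(n,7)$. This was proved in stages in [23, 20, 17] and completed by Li [15]. The non-existence half of our theorem follows quickly from it.

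The existence half is our main contribution. Homogenisation locates the defect in a region of size $L$ only to within $o(L)$, whereas we need a bounded error, and we cannot translate the defect back to the origin. When $n>d$ there is a second difficulty, even for constant couplings: no topological constraint prevents the core of the defect from spreading out as $L\to\infty$. We resolve both by a single estimate on the difference of two minimisers with the same boundary data.

### 1.1. Outline

In §2 we fix notation, and in §3 we state our main result, Theorem 3.2. In §4 we relate lattice minimisers to harmonic maps, prove the non-existence statement, and analyse the hedgehog. There we also reduce the existence statement to Theorem 4.11, which concerns a Dirichlet problem and is proved in §5. Some technical proofs are postponed to Appendix A.

## 2. Lattice and Geometric Preliminaries

### 2.1. Bonds and energies

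We give each nearest-neighbour bond $b=(x,x')$ of $\mathbb Z^d$ one orientation and a coupling $J_b>0$. For a function $w$ on $\mathbb Z^d$ and a set $G\subset\mathbb R^d$, let
$$Dw_b:=w(x')-w(x),\qquad E(w;G):=\sum_{b\text{ with an endpoint in }G}J_b|Dw_b|^2,$$
and $E(w):=E(w;\mathbb R^d)$. We also write
$$\mathcal Lw(x):=\sum_{x'\sim x}J_{xx'}\big(w(x)-w(x')\big).$$

Lattice functions are extended to $\mathbb R^d$ as constants on unit cubes. For a ball $B$, we let $\|w\|_B$ be the root mean square of $|w|$ over $B$, and we write $B_r:=B_r(0)$. Constants $c,C$ may depend on $d$, $n$ and the bounds on the couplings.

### 2.2. Minimisers

A *configuration* is a map $u:\mathbb Z^d\to\mathbb S^{n-1}$. It is a *minimiser in* $\Omega\subset\mathbb R^d$ if $E(u;G)\le E(v;G)$ whenever $G\subset\Omega$ is bounded and $v$ is a configuration equal to $u$ off $G$. Varying one spin gives, at each site of $\Omega$,
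$$\mathcal Lu=\lambda_uu,\qquad \lambda_u(x):=\tfrac12\sum_{x'\sim x}J_{xx'}|u(x)-u(x')|^2. \tag{2.1}$$

### 2.3. Cones

Let $k:=\min(d,n)$. We write $x=(z,y)\in\mathbb R^k\times\mathbb R^{d-k}$ and $\rho:=|z|$, and split vectors of $\mathbb R^n$ as $(a^\parallel,a^\perp)\in\mathbb R^k\times\mathbb R^{n-k}$. The *hedgehog* is
$$h(x):=(z/\rho,\,0)\in\mathbb S^{n-1}.$$
For $k\ge3$ it lies in $H^1_{\rm loc}$ and solves $-\Delta h=|\nabla h|^2h$ weakly, with $|\nabla h|^2=(k-1)\rho^{-2}$.

A *cone* is a map $K=Q\circ h\circ F$, where $Q\in O(n)$ and $F$ is an isometry of $\mathbb R^d$. Its *axis* is $A_K:=F^{-1}\{z=0\}$, which is a single point if $d\le n$. We say that $K$ is *centred at* $p$ if $p\in A_K$. In that case $K$ has mean zero on every ball $B_r(p)$, so its distance from any constant configuration in $\|\cdot\|_{B_r(p)}$ is $\sqrt2$.

Let $\Omega_L:=\{|z|<L\}$. For $X\in\mathbb R^k\subset\mathbb R^d$ with $|X|\le L/2$, define
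$$\mathcal M(L,X):=\{\text{minimisers in }\Omega_L\text{ which equal }h(\cdot-X)\text{ off }\Omega_L\}.$$
This set is non-empty, since it contains every limit of finite-volume minimisers with these boundary data. For fixed $L$, the set of pairs $(X,u)$ with $u\in\mathcal M(L,X)$ is compact in the product topology. Reversing the sign of $u^\perp$ preserves $\mathcal M(L,X)$; we call the result the *mirror image* of $u$. We denote the axis of $h(\cdot-X)$ by $A_X$.

## 3. Main Result

### 3.1. Ground states

We assume that

- **(J1)** the couplings $J_b$ are independent and identically distributed;
- **(J2)** $\Lambda^{-1}\le J_b\le\Lambda$ for some $\Lambda<\infty$.

No restriction is placed on $\Lambda$, and constant couplings are allowed.

**Definition 3.1 (Ground state).** A ground state is a minimiser in $\mathbb R^d$.

Since $|Du_b|^2=2-2u(x)\cdot u(x')$, these are the usual ground states of the Hamiltonian $-\sum_bJ_b\,u(x)\cdot u(x')$.

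### 3.2. Statement of the main result

**Theorem 3.2 (Existence of non-constant ground states).** *Let $n\ge5$ and $d\ge1$, and assume (J1) and (J2). Then the following hold almost surely.*

1. *If $d<\min(n,7)$, every ground state is constant.*
2. *If $d\ge\min(n,7)$, there is a non-constant ground state. More precisely, for each $\delta>0$ there are a ground state $u$ and a point $p$ such that, for every sufficiently large $r$, some cone $K$ centred at $p$ satisfies $\|u-K\|_{B_r(p)}\le\delta$.*

*Outline of the proof of part 2.*

1. At scale $L$, each $u\in\mathcal M(L,X)$ is close to $h(\cdot-X)$.
2. On passing to a scale smaller by a factor $\tau$, the distance from $u$ to a cone grows by at most a factor of order $\tau^{-\gamma}$, where $\gamma<\beta:=(k-2)/2$.
3. Two elements of $\mathcal M(L,X)$ may differ in the core, but their difference decays away from it with exponent $\beta$. Since $\gamma<\beta$, this keeps the two cores together. Applied to $u$ and its mirror image, it also keeps the core from spreading.
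4. Hence the minimisers nearly agree at the origin, unless the core is close to the origin. Kakutani's theorem provides an $X$ for which they do not nearly agree there. We then let $L\to\infty$.

## 4. Analysis of the energy at large scales

### 4.1. Regularity of minimisers

The results of this subsection use only (J2). We begin with the projection device of Hardt, Kinderlehrer and Lin [11]. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. For $a\in\mathbb R^n$ with $|a|<\frac14$, set
$$\Pi_a(w):=\frac{w-\chi(|w|)a}{|w-\chi(|w|)a|}.$$

**Lemma 4.1.** *If $|w|\ge\frac34$ then $\Pi_a(w)=w/|w|$. For all $w,w'\in\mathbb R^n$, the average over $a$ of $|\Pi_a(w)-\Pi_a(w')|^2$ is at most $C|w-w'|^2$. Likewise, for an $H^1$ map $w$, the average of $|\nabla(\Pi_a\circ w)|^2$ is at most $C|\nabla w|^2$.*

*Proof.* We have $|\Pi_a(w)-\Pi_a(w')|\le C|w-w'|/\min(|w-a|,\frac14)$, and $|w-a|^{-2}$ is locally integrable in $a$ because $n\ge3$. ∎

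**Lemma 4.2.** *Let $u$ be a minimiser in a convex set $\Omega$, and let $B=B_r(p)$ with $r\ge C$. Suppose that either $B\subset\Omega$ and $\kappa=0$, or $u$ agrees at the sites of $B\setminus\Omega$ with a map $g:B\to\mathbb S^{n-1}$ of Lipschitz constant $\kappa/r$. For $e\in\mathbb R^n$ put $\varepsilon:=\|u-e\|_B+\kappa$. Then*
$$E(u;B_{r/2}(p))\le C\varepsilon^2r^{d-2}.$$
*Moreover, there is $\varepsilon_0>0$ such that $\varepsilon\le\varepsilon_0$ implies $|u-e|\le C\varepsilon$ on $B_{r/2}(p)$.*

The proof is given in §A.1. In particular, if rescaled minimisers converge in $L^2_{\rm loc}$, then they converge locally uniformly on any open set where the limit is continuous. This remains true across a convex boundary with smooth data.

**Lemma 4.3.** *Let $u$ be a minimiser in $\Omega$, and let $\zeta$ be finitely supported in $\Omega$. Suppose that, for some unit vector $e$, we have $|u-e|\le\frac12$ on $\operatorname{supp}\zeta$ and its neighbours. Then $\sum_x\lambda_u|\zeta|^2\le\frac12E(\zeta)$.*

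*Proof.* The function $g:=u\cdot e-\frac34$ lies in $[\frac18,\frac14]$ at these sites. By (2.1), $\mathcal Lg\ge\lambda_u/2$ on $\operatorname{supp}\zeta$. Now use the inequality $\sum(\mathcal Lg/g)|\zeta|^2\le E(\zeta)$, which holds for any positive $g$. ∎

### 4.2. Homogenisation

Call a sequence $(p_j,r_j)$ *tempered* if $r_j\to\infty$ and $|p_j|\le r_j^q$ for some fixed $q$. Given such a sequence, write
$$\hat w_j:=w_j(p_j+r_j\,\cdot),\qquad \mu_j[w,w']:=r_j^{2-d}\sum_{b=(x,x')}J_b\,Dw_b\cdot Dw'_b\;\delta_{(x-p_j)/r_j}.$$
The next lemma is the classical method of oscillating test functions, made uniform in the centre. It is the only place where (J1) is used.

**Lemma 4.4.** *There is a deterministic $\bar a>0$ such that, almost surely, the following holds for every tempered sequence and every $\zeta\in C_c^\infty(\mathbb R^d)$. There are lattice functions $\zeta_j$, supported in $p_j+r_j\operatorname{supp}\zeta$, such that $\hat\zeta_j\to\zeta$ uniformly, $\mu_j[\zeta_j,\zeta_j]$ has bounded mass, and*
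$$\mu_j[\zeta_j,w_j]\rightharpoonup\bar a\,\nabla\zeta\cdot\nabla W\,dx \tag{4.1}$$
*whenever, on a neighbourhood of $\operatorname{supp}\zeta$, $\hat w_j\to W$ in $L^2$ and $\mu_j[w_j,w_j]$ has bounded mass.*

From now on we fix couplings for which this holds, and multiply them by a constant so that $\bar a=1$. The rest of the argument is deterministic. Lower bounds on length scales may depend on the couplings.

**Lemma 4.5.** *Let $(p_j,r_j)$ be tempered.*

1. *If $u_j$ is a minimiser in $B_{r_j}(p_j)$, a subsequence of $\hat u_j$ converges in $L^2(B_1)$ to a locally minimising harmonic map $U:B_1\to\mathbb S^{n-1}$.*
2. *If $u_j\in\mathcal M(r_j,X_j)$, $X_j/r_j\to X$ and $p_j\in\{z=0\}$, a subsequence of $\hat u_j$ converges in $L^2_{\rm loc}(\mathbb R^d)$ to a map $U$ equal to $h(\cdot-X)$ off $\Omega_1$. This map minimises the Dirichlet energy under compactly supported changes that preserve these data, and $\int_{B_R}|\nabla U|^2\le CR^d$ for $R\ge1$.*

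Lemmas 4.4 and 4.5 are proved in §A.2 and §A.3.

*Proof of Theorem 3.2, part 1.* We use the following theorem [15]: for $n\ge4$, the singular set of a minimising harmonic map into $\mathbb S^{n-1}$ has codimension at least $\min(n,7)$. In particular, it is empty in lower dimensions.

Let $u$ be a ground state. By Lemmas 4.2 and 4.5, some rescalings $u(r_j\,\cdot)$ with $r_j\to\infty$ converge in $L^2_{\rm loc}$ to an entire minimising map $U$ with $\int_{B_R}|\nabla U|^2\le CR^{d-2}$.

We claim that $U$ is constant. After adding dummy variables to $U$, we may assume $d\ge3$. By the monotonicity formula and compactness of minimisers [22, 11], $U$ has a tangent map at infinity. This map is minimising and homogeneous of degree zero. It is smooth by the theorem above, and so it is constant. Monotonicity then forces $U$ to equal a constant $e$.

Lemma 4.2 now gives $\sup_{B_{r_j/2}}|u-e|\to0$, so $u\equiv e$. ∎

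### 4.3. The reference cone

From now on we assume that $d\ge\min(n,7)$. Thus either $k=n\ge5$, or $7\le k=d<n$.

Consider the form $\int_{\mathbb S^{k-1}}|\nabla\Psi|^2-(k-1)|\Psi|^2$ on $\mathbb R^n$-valued fields with $h\cdot\Psi=0$. On fields tangent to $\mathbb S^{k-1}$ it is the form of the Hodge Laplacian minus $2(k-2)$, cf. [25]. On the components $\Psi^\perp$ it is that of the scalar Laplacian minus $k-1$. Its non-positive eigenvalues are therefore exactly the following:

- $3-k$, on the fields $a-(a\cdot h)h$ with $a^\perp=0$;
- $1-k$, on constant fields $a$ with $a^\parallel=0$, which occur only if $n>d$;
- $0$, on the fields $Th$ with $T$ an antisymmetric matrix.

Let $\nu$ be the least eigenvalue. Our hypothesis on $d$ and $n$ enters through the inequality
$$\beta^2+\nu\ge\tfrac14,\qquad\text{where }\beta:=\tfrac{k-2}2. \tag{4.2}$$
We put
$$\gamma_0:=\beta-\sqrt{\beta^2+\nu},\qquad\gamma:=\beta-\tfrac14,\qquad\text{so that}\qquad 1\le\gamma_0<\gamma<\beta.$$
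If $n\le d$ then $\gamma_0=1$.

Write $F(\varphi):=|\nabla\varphi|^2-(k-1)\rho^{-2}|\varphi|^2$ and $I(\varphi):=|\nabla\varphi|^2+\rho^{-2}|\varphi|^2$. Hardy's inequality $\int|\partial_\rho\varphi|^2\ge\beta^2\int\rho^{-2}|\varphi|^2$ and (4.2) show that
$$\int F(\Psi)\ge\frac14\int\rho^{-2}|\Psi|^2,\qquad\text{and hence}\qquad\int F(\Psi)\ge c\int I(\Psi), \tag{4.3}$$
for compactly supported $H^1$ fields with $h\cdot\Psi=0$. We also need a nonlinear version.

**Lemma 4.6 (Coercivity).** *If $\varphi\in H^1(\mathbb R^d;\mathbb R^n)$ has compact support and $|h+\varphi|=1$, then*
$$\int\big(|\nabla(h+\varphi)|^2-|\nabla h|^2\big)=\int F(\varphi)\ge c\int I(\varphi).$$

*Proof.* The identity follows from the equation for $h$ and from $h\cdot\varphi=-\frac12|\varphi|^2$. If $k\ge7$ then $\beta^2>k-1$, and Hardy's inequality gives the bound. The cases $k=n\in\{5,6\}$ are treated in §A.4. ∎

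**Lemma 4.7.** *Let $U=h+\varphi$ be a locally minimising harmonic map in $B_1$, and let $0\le\eta\le1$ be Lipschitz with compact support in $B_1$. Then*
$$\int_{\{\eta=1\}}I(\varphi)\le C\int_{\{0<\eta<1\}}\big(I(\varphi)+|\nabla\eta|^2|\varphi|^2\big), \tag{4.4}$$
*and consequently $\int_{B_{1/2}}I(\varphi)\le C\|\varphi\|_{B_1}^2$. After translating $X$ to the origin, (4.4) also holds for the map in Lemma 4.5(2), with $\eta$ compactly supported in $\mathbb R^d$.*

*Proof.* Let $\mathcal R$ be the integral on the right of (4.4). Put
$$\varphi_1:=\Pi_a(h+\eta\varphi)-h,\qquad\varphi_2:=\Pi_a(h+(1-\eta)\varphi)-h.$$
For any $\psi$, the average over $a$ of $I(\Pi_a(h+\psi)-h)$ is at most $CI(\psi)$. Where $|\psi|\le\frac18$, this holds because $\Pi_a$ is smooth near the sphere. Elsewhere it follows from Lemma 4.1 and $|\nabla h|\le C|\psi|/\rho$. We can thus choose $a$ so that the integrals of $I(\varphi_1)$ and $I(\varphi_2)$ over $\{0<\eta<1\}$ are at most $C\mathcal R$.

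The map $h+\varphi_2$ is a competitor for $U$. By the equation for $h$, minimality gives $\int\big(F(\varphi_2)-F(\varphi)\big)\ge0$. Since $\varphi_2=0$ on $\{\eta=1\}$, we get $\int_{\{\eta=1\}}F(\varphi)\le C\mathcal R$. Hence $\int F(\varphi_1)\le C\mathcal R$, and Lemma 4.6 applied to $\varphi_1$ proves (4.4). The bound on $B_{1/2}$ follows by hole-filling [10, Ch. V, Lemma 3.1]. ∎

A *Jacobi field* is a field $\Phi$ with $h\cdot\Phi=0$ which, away from the axis, is locally $H^1$ and satisfies
$$\operatorname{div}\big(Th\cdot\nabla\Phi+T\Phi\cdot\nabla h\big)=0\qquad\text{for all antisymmetric }T. \tag{4.5}$$
The left side equals $Th\cdot(\Delta\Phi+|\nabla h|^2\Phi)$. Thus (4.5) is the Euler–Lagrange equation of $\int F$ on fields orthogonal to $h$. It can also be written as the elliptic system
$$\Delta\Phi+|\nabla h|^2\Phi+2(\nabla h:\nabla\Phi)h=0.$$

**Lemma 4.8.** *There is $\alpha>0$ such that every Jacobi field $\Phi\in H^1(B_{1/2})$ has a decomposition*
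$$\Phi=\Phi_0+\rho^{-\gamma_0}a+\Phi_+,$$
*orthogonal on every ball $B_s$, with the following properties. The field $\Phi_0$ is the derivative at $h$ of a smooth family of cones, $a^\parallel=0$, and $\Phi_0^\perp$ and $\Phi_+^\perp$ have mean zero on $B_{1/2}$. For $s\le\frac12$,*
$$\|\Phi_+\|_{B_s}\le Cs^\alpha\|\Phi\|_{B_{1/2}},\qquad\|\Phi\|_{B_s}\le Cs^{-\gamma_0}\|\Phi\|_{B_{1/2}}.$$

*Proof.* By Hardy's inequality, test fields vanishing near the axis are dense, so the weak equation holds across the axis. By (4.3), the form $\int_{\mathbb S^{d-1}}F$ on fields orthogonal to $h$ has compact resolvent, and its eigenvalues exceed $-(d-2)^2/4$. We expand $\Phi$ in its eigenfields. Of the two radial solutions for each eigenvalue, only the one with the larger exponent is in $H^1$. Thus $\Phi$ is an orthogonal sum of homogeneous $H^1_{\rm loc}$ Jacobi fields, with degrees in a fixed sequence tending to $+\infty$. Let $\Phi_+$ collect the terms of positive degree. It remains to identify the others.

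If $d=k$, the list of eigenvalues above gives the translations $\partial_{z_i}h$, the fields $\rho^{-\gamma_0}a$ with $a^\parallel=0$, and the rotations $Th$.

If $d>k=n$, let $\Psi$ be a homogeneous $H^1_{\rm loc}$ Jacobi field of degree $\alpha'\le0$. Difference quotients and (4.3) show that all its $y$-derivatives are $H^1_{\rm loc}$ Jacobi fields. Each derivative lowers the degree by one, so they eventually vanish. Hence $\Psi$ is a polynomial in $y$, say of degree $l$. Its leading coefficients are Jacobi fields on $\mathbb R^k$ of degree $\alpha'-l$, so $\alpha'-l\ge-1$. Therefore $\Psi$ is a combination of the fields $\partial_{z_i}h$, $Th$ and $y_j\partial_{z_i}h$. The last of these generate rotations of the axis. ∎

**Lemma 4.9.** *Let $O$ be $\mathbb R^d$ or a cylinder $\{|z-z_0|<1\}$ with $|z_0|\le\frac12$. Let $\Phi\in H^1_{\rm loc}(\{\rho>0\})$ be a Jacobi field in $O$ which vanishes off $O$. If*
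$$\|\Phi\|_{B_{\rho/8}(x)}\le C\rho^{-\beta}(1+|x|)^{1/(16d)}\qquad\text{for all }x\in O\text{ with }\rho>0,$$
*then $\Phi=0$.*

*Proof.* By elliptic estimates, $\Phi$ is locally Lipschitz off the axis and obeys the same bound pointwise. Let $f(z,y)$ be the root mean square of $|\Phi(\cdot,y)|$ over the sphere of radius $\rho$, and put
$$G:=\big(\rho^{-\beta-1/4}+\rho^{-\beta+1/4}\big)(1+|x|^2)^{1/(16d)}.$$
Direct computation and (4.2) give
$$\Delta G\le\big(-\beta^2+\tfrac1{16}+\tfrac18\big)\rho^{-2}G\le\nu\rho^{-2}G.$$
The ratio $f/G$ tends to zero as $\rho\to0$ and as $|x|\to\infty$. For $t>0$, the function $g:=(f-tG)_+$ therefore has compact support off the axis.

Test the Jacobi equation with $(g/f)\Phi$, and use the definition of $\nu$ on each sphere. This gives $\int\nabla f\cdot\nabla g+\nu\rho^{-2}fg\le0$. Subtracting the opposite inequality for $tG$, we obtain $\int|\nabla g|^2+\nu\rho^{-2}g^2\le0$. Hardy's inequality and (4.2) force $g=0$. Now let $t\to0$. ∎

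### 4.4. The Dirichlet problem in $\Omega_L$

**Lemma 4.10.** *In Lemma 4.5(2) we have $U=h(\cdot-X)$, and the convergence is locally uniform on $\mathbb R^d\setminus A_X$.*

*Proof.* Translate $X$ to the origin, and let $P(R):=\int_{B_R}I(U-h)$. Since $\rho\le\frac32$ on the support of $U-h$, (4.4) gives $P(R)\le C\big(P(R+1)-P(R)\big)$. So $P$ either vanishes or grows exponentially, and Lemma 4.5 excludes the latter. Uniform convergence follows from Lemma 4.2. ∎

The next section is devoted to the following result.

**Theorem 4.11.** *For each $\delta>0$ there is $R<\infty$ such that, for all large $L$, there exist $X$, $u\in\mathcal M(L,X)$ and $p$ with $|p|\le R$ which have the following property. For every $r\in[R,L/4]$, some cone $K$ centred at $p$ satisfies $\|u-K\|_{B_r(p)}\le\delta$.*

*Proof of Theorem 3.2, part 2.* Let $L\to\infty$ along a subsequence for which $p$ converges and $u$ converges pointwise. The limit is a ground state. It inherits the stated property for all $r\ge R$, by compactness of the orthogonal groups. If $\delta<\sqrt2$, it is not constant. ∎

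## 5. Proof of Theorem 4.11

We fix $m:=8d^2$, and call a ball $B_r(p)$ *admissible* if $|p|\le r^{2m}$.

### 5.1. Passing to a smaller scale

The following lemma combines the compactness method of Avellaneda and Lin [3] with the excess decay argument for integrable cones [1, 24].

**Lemma 5.1.** *There are $\theta\in(0,\frac12)$ and $c_1,C_1,\delta_*>0$, and for each $\delta\in(0,\delta_*]$ a radius $r(\delta)$, with the following property. Let $u$ be a minimiser in an admissible ball $B_r(p)$ with $r\ge r(\delta)$. Suppose that $\|u-K\|_{B_r(p)}\le\delta$ for a cone $K$ centred at $p$. Then:*

1. *$\|u-K\|_{B_{\theta r}(p)}\le\theta^{-\gamma}\delta$.*
2. *If also $\|u^\perp\|_{B_r(p)}\le c_1\delta$, there is a cone $K'$ with $\operatorname{dist}(p,A_{K'})\le C_1\delta r$ and $\|u-K'\|_{B_{\theta r}(p)}\le2^{-d}\delta$.*

The extra hypothesis in part 2 is void when $n\le d$.

*Proof.* By Lemma 4.5(1), it suffices to prove the conclusions, with strict inequalities, for minimising harmonic maps in $B_1$ and all small $\delta$. Suppose that they fail for maps $U_l$ and $\delta_l\to0$. After rotating the domain, the cones are $Q_lh$, and we may assume that $Q_l\to Q$.

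By Lemma 4.7, the fields $\Phi_l:=(Q_l^{-1}U_l-h)/\delta_l$ are bounded in $H^1(B_{1/2})$. A subsequence converges to some $\Phi$, weakly in $H^1$ and strongly in $L^2$, with $\|\Phi\|_{B_{1/2}}\le2^{d/2}$. Since $h\cdot\Phi_l=-\frac12\delta_l|\Phi_l|^2$, we have $h\cdot\Phi=0$. Every harmonic map $U$ into the sphere satisfies $\operatorname{div}(TU\cdot\nabla U)=0$. Subtracting these identities for $Q_l^{-1}U_l$ and $h$ gives (4.5) in the limit. So Lemma 4.8 applies to $\Phi$.

As $\gamma_0<\gamma$, part 1 holds for large $l$, provided that $\theta$ was fixed small enough.

Under the hypothesis of part 2, $Q$ preserves $\mathbb R^k$. Since $h$ has mean zero, the mean of $\Phi^\perp$ over $B_{1/2}$ has norm at most $Cc_1$. Hence $|a|\le Cc_1$ in Lemma 4.8. Because $h\in H^1_{\rm loc}$, there are cones
$$K_l'=Q_l(h+\delta_l\Phi_0)+o(\delta_l)\qquad\text{in }L^2(B_1),$$
whose axes pass within $C_1\delta_l$ of the origin. Then
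$$\limsup_{l\to\infty}\delta_l^{-1}\|U_l-K_l'\|_{B_\theta}\le C\theta^\alpha+Cc_1\theta^{-\gamma_0}.$$
This is less than $2^{-d}$ if we fix first $\theta$ and then $c_1$ small enough, which is a contradiction. ∎

### 5.2. Comparing two minimisers

**Definition 5.2 (Core).** Let $u\in\mathcal M(L,X)$, $0<\delta\le\frac1{100}$ and $\sigma\ge1$. Put $s(p):=\max(\sigma,|p|^{1/m})$. A non-empty closed set $S\subset\Omega_L$ is a *$(\delta,\sigma)$-core* of $u$ if:

- **(C1)** $|\operatorname{dist}(x,S)-\operatorname{dist}(x,A_X)|\le\delta L$ for all $x\in\Omega_L$ with $|x|\le L^{2m}$.
- **(C2)** Whenever $p\in S$ and $s(p)\le r\le L/4$, there is a cone $K$ centred at $p$ such that $\|u-K\|_{B_r(p)}\le\delta$, and $|\operatorname{dist}(\cdot,S)-\operatorname{dist}(\cdot,A_K)|\le\delta r$ on $B_{r/4}(p)$.

We call the balls in (C2) the *core balls of level $\sigma$*. They are admissible, and by (C1) they lie in $\Omega_L$. A $(\delta,\sigma)$-core is also a $(\delta,\sigma')$-core for every $\sigma'\ge\sigma$.

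For $x\in\Omega_L\setminus S$, define
$$d_S(x):=\min(\operatorname{dist}(x,S),L),\qquad B(x):=B_{d_S(x)/4}(x),\qquad\ell(x):=\max\big(\sigma,(|x|+d_S(x))^{1/m}\big).$$
The following is the central estimate of the paper.

**Proposition 5.3.** *There are $C_0$, $\delta_1\in(0,\delta_*]$ and $\sigma_1$ with the following property. If $u,v\in\mathcal M(L,X)$ and $S$ is a $(\delta_1,\sigma)$-core of $u$ with $\sigma\ge\sigma_1$, then*
$$\|u-v\|_{B(x)}\le C_0\big(\ell(x)/d_S(x)\big)^\beta\qquad\text{for all }x\in\Omega_L\setminus S. \tag{5.1}$$

We first note a consequence of (5.1). Let $p\in S$ and $t\le R\le L$, and let $A$ be the axis of a cone centred at $p$. Suppose that $\ell\le t$ and $|\operatorname{dist}(\cdot,S)-\operatorname{dist}(\cdot,A)|\le t$ on $B_R(p)$. Then
$$\|u-v\|_{B_R(p)}\le C(t/R)^\beta. \tag{5.2}$$
Indeed, the part of $B_R(p)$ within $2t$ of $A$ has volume at most $Ct^kR^{d-k}$. Cover the rest of $B_R(p)\cap\Omega_L$ by balls $B(x)$ of bounded overlap. By (5.1), their contribution to $\int|u-v|^2$ is at most
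$$C\int_{B_{2R}(p)}\big(t/\operatorname{dist}(x,A)\big)^{k-2}\,dx\le Ct^{k-2}R^{d-k+2}.$$

We next prove (5.1) under an additional hypothesis. We use a blow-up argument in weighted norms, of a kind familiar from gluing constructions such as [18].

**Lemma 5.4.** *There are $C_0$ and $\delta_0>0$ such that (5.1) holds whenever $u,v\in\mathcal M(L,X)$, $S$ is a $(\delta_0,\sigma)$-core of $u$, and*
$$\|u-v\|_B\le\delta_0\qquad\text{for every core ball }B\text{ of level }\sigma. \tag{5.3}$$

*Proof.* Write $\varphi:=v-u$ and
$$M:=\sup_{x\in\Omega_L\setminus S}\|\varphi\|_{B(x)}\big(d_S(x)/\ell(x)\big)^\beta\le2L^\beta.$$
If the lemma is false, there is a sequence of examples with $\delta_0=\delta_j\to0$ and $M\to\infty$. We suppress the index $j$ where possible. Choose $x_j$ at which the quantity in the supremum is at least $M/2$. Since $|\varphi|\le2$, we have $d_S(x_j)/\ell(x_j)\to\infty$. Put $\psi:=\varphi/\|\varphi\|_{B(x_j)}$. As $d_S$ is 1-Lipschitz,
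$$\|\psi\|_{B(x)}\le2\Big(\frac{d_S(x_j)}{d_S(x)}\Big)^\beta\Big(1+\frac{2|x-x_j|}{d_S(x_j)}\Big)^{\beta/m},\qquad\text{and}\qquad\frac\beta m\le\frac1{16d}. \tag{5.4}$$

*Step 1: rescaling.* Suppose first that $d_S(x_j)/L\to0$. Let $r_j:=d_S(x_j)$, and let $p_j$ be a point of $S$ nearest to $x_j$. Then $s(p_j)\le\ell(x_j)=o(r_j)$, so $(p_j,r_j)$ is tempered. Apply (C2) and (5.3) at radius $R_jr_j$, where $R_j\to\infty$ slowly. Along a subsequence, $\hat u$ and $\hat v$ converge in $L^2_{\rm loc}(\mathbb R^d)$ to the same cone, and the rescaled $d_S$ converges locally uniformly to the distance from its axis.

Otherwise, $d_S(x_j)\ge cL$ along a subsequence. Let $r_j:=L$, and let $p_j$ be the projection of $x_j$ onto $\{z=0\}$. Then $|p_j|\le\ell(x_j)^m\le L^m$ for large $j$. Lemma 4.10 and (C1) give the same conclusions, with the distance truncated at $1$ and considered inside the limiting cylinder.

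In either case, choose coordinates in which the limiting cone is $h$. The limiting domain $O$ is as in Lemma 4.9. By Lemma 4.2, $\hat u$ and $\hat v$ converge to $h$ locally uniformly off the axis.

*Step 2: compactness.* We have $v\cdot\varphi=-u\cdot\varphi=\frac12|\varphi|^2$, and $\varphi=0$ off $\Omega_L$. So (2.1) gives $\psi\cdot\mathcal L\psi=\frac12(\lambda_u+\lambda_v)|\psi|^2$ at every site. For finitely supported $\eta$, summation by parts yields
$$E(\eta\psi)=\frac12\sum_x(\lambda_u+\lambda_v)\,\eta^2|\psi|^2+\sum_{b=(x,x')}J_b(D\eta_b)^2\,\psi(x)\cdot\psi(x').$$
Let $\eta$ be a cut-off which, after rescaling, is supported in a small ball off the axis. By Lemma 4.3, the first term on the right is at most $\frac12E(\eta\psi)$. By (5.4), the second is $O(r_j^{d-2})$.

Hence $\mu_j[\psi,\psi]$ and the rescaled sums of $\lambda_u|\psi|^2$ are locally bounded off the axis. Along a subsequence, $\hat\psi\to\Phi$ in $L^2_{\rm loc}(\{\rho>0\})$, where $\Phi$ is locally $H^1$ and vanishes off $O$. The rescaled balls $B(x_j)$ converge to a ball at positive distance from the axis, so $\Phi\ne0$. Since $(u+v)\cdot\psi=0$, we have $h\cdot\Phi=0$.

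*Step 3: the limit equation.* Let $T$ be antisymmetric. By (2.1), the current $J_b\,Tu(x)\cdot u(x')$ is divergence-free in $\Omega_L$, and so is that of $v$. Their normalised difference is
$$J_b\Big[T\big(v(x)+u(x')\big)\cdot D\psi_b+D(T\psi\cdot u)_b\Big].$$
By Step 2, $T\psi\cdot u$ has locally bounded rescaled energy off the axis, and its rescalings converge to $T\Phi\cdot h$. Take $\zeta\in C_c^\infty(O\cap\{\rho>0\})$ and test with $\zeta_j$ from Lemma 4.4. By (4.1) and the uniform convergence of $\hat u$ and $\hat v$,
$$0=\int\nabla\zeta\cdot\big[2\,Th\cdot\nabla\Phi+\nabla(T\Phi\cdot h)\big]=\int\nabla\zeta\cdot\big[Th\cdot\nabla\Phi+T\Phi\cdot\nabla h\big].$$
Thus $\Phi$ is a Jacobi field in $O$. Now (5.4) and Lemma 4.9 give $\Phi=0$, a contradiction. ∎

*Proof of Proposition 5.3.* We take $\delta_1\le\delta_0$ and verify (5.3) by downward induction on the level. At levels above $L$ there are no core balls. Suppose that (5.3) holds at a level $\sigma'\ge\sigma$, so that (5.1) holds at that level. Let $B_r(p)$ be a core ball of level $\max(\sigma,\sigma'/2)$, and put $R:=\theta^{-N}r$. We shall choose the integer $N$ first, then $\delta_1$, and then $\sigma_1$.

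If $R>L/16$, then $r\ge\theta^NL/16$. Since $L\ge\sigma_1$, Lemma 4.10 gives $\|u-v\|_{B_r(p)}\le\delta_0$ for $\sigma_1$ large.

Otherwise, let $K$ be the cone provided by (C2) at radius $4R$. For $\delta_1$ small, the distances to $S$ and to $A_K$ differ by at most $2r$ on $B_R(p)$. For $\sigma_1$ large, the function $\ell$ of level $\sigma'$ satisfies
$$\ell\le\max\big(\sigma',\,|p|^{1/m}+(2R)^{1/m}\big)\le2r\qquad\text{on }B_R(p).$$
So (5.2) gives $\|u-v\|_{B_R(p)}\le C\theta^{N\beta}$, with $C$ independent of $N$. For $\delta_1$ small, both $u$ and $v$ are then within $2C\theta^{N\beta}$ of $K$ on $B_R(p)$.

Fix $N$ so that $2C\theta^{N(\beta-\gamma)}\le\min(\delta_0/2,\delta_*)$. Applying Lemma 5.1(1) $N$ times to each of $u$ and $v$, we find that both are within $\delta_0/2$ of $K$ on $B_r(p)$. This completes the induction, and Lemma 5.4 gives (5.1). ∎

### 5.3. Existence of cores

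**Proposition 5.5.** *For each $\delta'\in(0,\delta_1]$ there is $\sigma\ge\sigma_1$ such that, for all large $L$ and all $|X|\le L/2$, every $u\in\mathcal M(L,X)$ has a $(\delta',\sigma)$-core.*

*Proof.* We choose $\delta$ small in terms of $\delta'$, then $\sigma$ large, and then $L$ large. Every ball $B_r(q)$ to which we apply Lemma 5.1 will satisfy $r\ge c\,s(q)$, with $c>0$ independent of $\sigma$ and $L$. For large $\sigma$, these balls are therefore admissible and large enough. We also use the fact that translating a cone by $tr$ changes it by at most $Ct$ in $\|\cdot\|_{B_r(q)}$.

*Case 1: $d\le n$.* Let $r_i:=(\theta/2)^iL/2$, and define $\tau$ by
$$\theta^{-d/2}\tau^{-\gamma}\delta=\delta'.$$
We construct points $q_i$ and cones $K_i$ centred at $q_i$ such that
$$\|u-K_i\|_{B_{r_i}(q_i)}\le\delta \tag{5.5}$$
and $|q_i-q_{i-1}|\le C_1\delta r_{i-1}$. By Lemma 4.10 we may start with $q_0=X$.

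Suppose that the construction has reached $i$. Then $\{q_i\}$ is a $(\delta',\tau r_i)$-core. Indeed, for radii between $\tau r_i$ and $r_i$, (C2) follows by iterating Lemma 5.1(1). For larger radii it follows by translating the cones $K_l$ with $l<i$, because $|q_i-q_l|\le C\delta r_l$. The same bound with $l=0$ gives (C1).

If $\tau r_i\le s(q_i)$, then $\{q_i\}$ is a $(\delta',\sigma)$-core and we stop. Otherwise, apply Proposition 5.3 at level $\tau r_i$, with $v$ the mirror image of $u$. We have $\ell\le2\tau r_i$ on $B_{r_i}(q_i)$ when $\sigma$ is large, so (5.2) gives
$$\|u^\perp\|_{B_{r_i}(q_i)}\le C\tau^\beta\le C(\delta/\delta')^{\beta/\gamma}\le c_1\delta.$$
The last inequality holds for small $\delta$ because $\beta>\gamma$. Lemma 5.1(2) now supplies $K_{i+1}$ and its centre $q_{i+1}$. Since $B_{r_{i+1}}(q_{i+1})\subset B_{\theta r_i}(q_i)$, (5.5) holds for $i+1$. The construction eventually stops because $r_i\to0$.

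*Case 2: $d>n$.* Let $S$ be the set of sites in $\Omega_L$ that belong to a bond with $|Du_b|>1/(2d)$. Fix $\omega>0$ small in terms of $\delta'$. For small $\delta$ and large $r$, the following holds.

> (∗) If $B_r(q)\subset\Omega_L$ and $\|u-K\|_{B_r(q)}\le\delta$, with $K$ centred at $q$, then each point of $S\cap B_{0.9r}(q)$ is within $\omega r$ of $A_K$, and each point of $A_K\cap B_{0.9r}(q)$ is within $\omega r$ of $S$.

The first assertion follows from Lemma 4.2. If the second failed, the multilinear interpolation of $u$ would have no zero on some $k$-dimensional disc of radius $\omega r/2$, normal to $A_K$ and centred on it. On the boundary of this disc, the interpolation is uniformly close to $K$, by Lemma 4.2. But $K$ has degree $\pm1$ there since $k=n$, a contradiction.

Lemma 4.10 and (∗) show that $S$ is non-empty and satisfies (C1).

To prove (C2), fix $p\in S$ with $s(p)\le L/4$, and let $r_i:=(\theta/4)^iL/2$. As long as $r_i\ge s(p)$, we construct cones $K_i$ centred at points $q_i$ such that (5.5) holds and $|p-q_i|\le r_i/2$. By Lemma 4.10, we may take $q_0$ to be the projection of $p$ onto $A_X$.

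Given $K_i$, let $q$ be the projection of $p$ onto $A_{K_i}$. Then $|p-q|\le\omega r_i$ by (∗), and $\|u-K_i\|_{B_{r_i/2}(q)}\le2^{d/2}\delta$. Lemma 5.1(2) gives a cone $K_{i+1}$, centred at a point $q_{i+1}$ within $C\delta r_i$ of $q$, with
$$\|u-K_{i+1}\|_{B_{\theta r_i/2}(q)}\le2^{-d/2}\delta.$$
For small $\omega$ and $\delta$, both required properties follow for $i+1$.

Finally, given $s(p)\le r\le L/4$, choose $i$ with $r_{i+1}<2r\le r_i$. Translate $K_i$ by at most $\omega r_i$ so that it is centred at $p$. By (5.5) and (∗), (C2) holds with constant $C(\delta+\omega)\le\delta'$. ∎

### 5.4. Steering the core to the origin

*Proof of Theorem 4.11.* We may assume that $\delta\le\delta_1$ is as small as we wish. Take $\sigma$ from Proposition 5.5 with $\delta'=\delta$, and let $L$ be large. For $|X|\le L/2$, define
$$Z(X):=\operatorname{conv}\{u^\parallel(0):u\in\mathcal M(L,X)\}\subset\mathbb R^k.$$
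This set-valued map has closed graph and non-empty convex values in the unit ball.

By Lemma 4.10, if $|X|\ge L/4$ then each element of $Z(X)$ is within $\frac12$ of $-X/|X|$. Hence $X\mapsto X+Z(X)$ maps the closed ball of radius $L/2$ into itself. Kakutani's fixed point theorem gives an $X$ with
$$0\in Z(X).$$
Fix this $X$, any $u\in\mathcal M(L,X)$, and a $(\delta,\sigma)$-core $S$ of $u$. We claim that $r:=d_S(0)$ is bounded independently of $L$.

Suppose that $r\ge\sigma$. There is a cone $K$ with
$$\operatorname{dist}(0,A_K)\ge r/2,\qquad\|u-K\|_{B_{r/4}}\le C\delta.$$
If $r\le L/32$, this follows from (C2) at radius $8r$ about a point of $S$ nearest to the origin. Otherwise it follows from Lemma 4.10 and (C1).

Let $v\in\mathcal M(L,X)$ and $0<t<\frac14$. Proposition 5.3 gives
$$\|v-K(0)\|_{B_{tr}}\le Ct+Ct^{-d/2}\Big[\delta+\Big(\frac{\max(\sigma,r^{1/m})}{r}\Big)^\beta\Big].$$
Choose $t$ small, then $\delta$ small (which fixes $\sigma$), and then $R\ge\sigma$ large. If $r\ge R$, Lemma 4.2 shows that $|v(0)-K(0)|<\frac14$ for every $v\in\mathcal M(L,X)$. In particular, $|v(0)-u(0)|<\frac12$.

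Taking $v$ to be the mirror image of $u$ gives $|u^\perp(0)|<\frac14$. Consequently, for every $v\in\mathcal M(L,X)$,
$$u^\parallel(0)\cdot v^\parallel(0)\ge\tfrac{15}{16}-\tfrac12>0.$$
This contradicts $0\in Z(X)$. Therefore $r<R$, and for $L>R$ the set $S$ contains a point $p$ with $|p|<R$. Since $s(p)\le R$, the theorem follows from (C2). ∎

## 6. Conclusion

For spins with $n\ge5$ components, we have shown that the disordered ferromagnet has non-constant ground states exactly when $d\ge\min(n,7)$. The defects we construct are points when $d\le n$ and sheets of codimension $n$ when $d>n$. They persist at any strength of disorder because of (4.2), which says that a translation or spreading of the core leaves a tail in the far field that decays too slowly to be produced by the core alone.

Two questions are left open. First, our result does not cover $n\le4$, and so says nothing about Ising, XY or Heisenberg spins. The method stops at $n=4$, where $\beta^2+\nu=0$ and the translation mode becomes critical. Second, it would be interesting to know whether these ground states give rise to Gibbs states at low positive temperature.

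## Appendix A. Regularity, Homogenisation and Coercivity: Proofs

### A.1. Proof of Lemma 4.2

All balls are centred at $p$ unless stated otherwise. If $B_{3r/4}\subset\Omega$, replace $g$ by the constant $e$. Otherwise, by convexity, $B\setminus\Omega$ contains a fixed fraction of the sites of $B$, and so $|g-e|\le C\varepsilon$. In both cases $\|u-g\|_B\le C\varepsilon$.

Let $r/2\le s<t\le2r/3$ with $t-s\ge4$. Take a cut-off $\eta$ equal to $1$ on $B_{s+1}$ and supported in $B_{t-1}$. Compare $u$ with $\Pi_a(u+\eta(g-u))$ and average over $a$. Lemma 4.1 gives
$$E(u;B_s)\le C\big[E(u;B_t)-E(u;B_s)\big]+C\varepsilon^2r^d(t-s)^{-2}.$$
For $t-s<4$ this inequality is trivial. Hole-filling [10, Ch. V, Lemma 3.1] proves the energy bound.

Let $w$ solve $\mathcal Lw=0$ in $\Omega\cap B_{r/2}$ and equal $u$ elsewhere, and put $\psi:=u-w$. Then $E(\psi)\le C\varepsilon^2r^{d-2}$. Let $\psi_t$ be the componentwise truncation of $\psi$ at height $t$. Testing $\mathcal L\psi=\lambda_uu$ with $\psi_t$ gives $E(\psi_t)\le Ct\varepsilon^2r^{d-2}$. The Poincaré inequality, and the Sobolev inequality with an exponent $q>2$, yield
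$$\|\psi\|_B^2\le C\big(t\varepsilon^2+t^{2-q}\varepsilon^q\big).$$
Taking $t=\sqrt\varepsilon$, we get $\|\psi\|_B\le C\varepsilon^{1+c}$ for $\varepsilon\le1$.

We now use the De Giorgi–Nash–Moser Hölder estimate for uniformly elliptic conductances [8]. It holds up to the boundary, since the complement of a convex set has uniformly positive density. It gives $\operatorname{osc}_{B_{\vartheta r}}w\le C\vartheta^{\alpha'}\varepsilon$ for some $\alpha'\in(0,1)$, whenever $C/r\le\vartheta\le\frac14$. Hence
$$\inf_{e'}\|u-e'\|_{B_{\vartheta r}}+\vartheta\kappa\le C\big(\vartheta^{\alpha'}+\vartheta^{-d/2}\varepsilon^c\big)\varepsilon\le\varepsilon/2,$$
if we fix first $\vartheta$ and then $\varepsilon_0$ small enough.

Iterate this estimate about any point of $B_{r/2}$, starting at radius $r/2$ and ending at a bounded radius. The differences between successive means of $u$ are bounded by a geometric series with sum $C\varepsilon$. At a bounded radius, the mean square oscillation controls the pointwise oscillation. This proves $|u-e|\le C\varepsilon$. ∎

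### A.2. Proof of Lemma 4.4

Write $\nabla_lf(x):=f(x+e_l)-f(x)$, let $\nabla_l^*$ be the adjoint, and let $J_l(x)$ be the coupling of the bond $(x,x+e_l)$. Call a stationary random field *local* if its value at the origin is a bounded function of finitely many couplings. We use two classical facts; see [14, Ch. 7] and [6].

First, for each $i$ there is a stationary field $G_i$, an $L^2$ limit of gradients of local fields, such that $\big(J_l(\delta_{il}+G_{il})\big)_l$ is divergence-free. By cubic symmetry, its mean is $\bar ae_i$ for a scalar $\bar a>0$.

Second, every stationary divergence-free field in $L^2$ with mean zero is an $L^2$ limit of fields $\sum_{l'}\nabla^*_{l'}\varsigma_{l'l}$, with $\varsigma$ local and antisymmetric.

For each rational $\epsilon\in(0,1)$, there are therefore local fields $\chi_i$, $\varsigma_i$ and $R_i$ with
$$J_l(\delta_{il}+\nabla_l\chi_i)=\bar a\delta_{il}+\sum_{l'}\nabla_{l'}^*\varsigma_{i,l'l}+R_{il},\qquad\mathbb E|R_i|^2\le\epsilon^2,\qquad\mathbb E|\nabla\chi_i|^2\le C. \tag{A.1}$$
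Local fields are bounded and finitely dependent. By Hoeffding's inequality and the Borel–Cantelli lemma, almost surely the averages of $|R_i|^2$ and $|\nabla\chi_i|^2$ converge to their expectations along every tempered sequence of balls.

With $\xi:=(x-p_j)/r_j$, set
$$\zeta_j(x):=\zeta(\xi)+r_j^{-1}\sum_i\chi_i(x)\,\partial_i\zeta(\xi).$$
Then $r_jJ_l\nabla_l\zeta_j=\sum_i\partial_i\zeta(\xi)\,J_l(\delta_{il}+\nabla_l\chi_i)+O_\epsilon(r_j^{-1})$. Substitute (A.1), multiply by $r_j^{1-d}f(\xi)\nabla_lw_j$ for a smooth $f$, and sum over $x$ and $l$.

The first term converges to $\bar a\int f\,\nabla\zeta\cdot\nabla W$. The second is $O_\epsilon(r_j^{-1})$ after summation by parts, since the second differences of $w_j$ cancel by antisymmetry. The third is $O(\epsilon)$ by the Cauchy–Schwarz inequality. These error bounds depend on $w_j$ only through its rescaled energy. Letting $\epsilon\to0$ slowly with $j$ proves the lemma. ∎

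### A.3. Proof of Lemma 4.5

Lemma 4.2 bounds the rescaled energies locally. This gives the $L^2_{\rm loc}$ compactness and the energy bound in part 2. By (4.1) and $|Dw|^2\ge2D\zeta_j\cdot Dw-|D\zeta_j|^2$, any weak limit $\mu$ of $\mu_j[u_j,u_j]$ satisfies $\mu\ge|\nabla U|^2dx$. In part 2, all energies below count only the bonds with an endpoint in $\Omega_{r_j}$, and all integrals are restricted to $\Omega_1$.

Let $V$ be a competitor for $U$. Choose a ball $B$ such that $V-U$ is compactly supported in $B$ and $\mu(\partial B)=0$. Let $\eta$ be a cut-off supported in $B$ and equal to $1$ there, except in a thin closed annulus $A$ along $\partial B$ on which $V=U$.

Let $W$ be a smooth $\mathbb R^n$-valued approximation of $V$ in $H^1(B)$. By Lemma 4.4, there are lattice functions $W_j$ such that, near $\overline B$, $\hat W_j\to W$ uniformly and $\mu_j[W_j,W_j]\rightharpoonup|\nabla W|^2dx$. In part 2, we take $W=h(\cdot-X)$ near $\partial\Omega_1$ and outside $\Omega_1$. We then interpolate between $W_j$ and the exact boundary data in a thin layer. The limiting energy of this layer tends to zero with its width.

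Set $w_j:=(1-\eta)u_j+\eta W_j$, with $\eta$ rescaled, and fix $t\in(0,\frac14)$. On a bond where $|w_j|\ge1-t$ at both ends, $\Pi_a$ increases the energy by a factor of at most $(1-t)^{-2}$. On the other bonds, and on those meeting $A$, we use Lemma 4.1. Comparing $u_j$ with $\Pi_a(w_j)$, averaging over $a$ and letting $j\to\infty$, we obtain
$$\int_B|\nabla U|^2\le\frac1{(1-t)^2}\int_B|\nabla W|^2+C\int_{B\cap\{|W|\le1-t/2\}}|\nabla W|^2+C\mu(A)+C\int_A\big(|\nabla W|^2+|\nabla\eta|^2|W-U|^2\big).$$
Now let $W\to V$, then $t\to0$, and finally let the width of $A$ tend to zero. This gives $\int_B|\nabla U|^2\le\int_B|\nabla V|^2$. ∎

### A.4. Proof of Lemma 4.6 for $k=n\in\{5,6\}$

By integrating over $y$, we may assume that $d=k$. Write $\mathcal E:=\int F(\varphi)$.

By Rellich's theorem, the least eigenvalue of the form
$$\int_{\mathbb S^{k-1}}|\nabla\Psi|^2-(k-1)|\Psi|^2+C|h\cdot\Psi|^2,$$
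on all $\mathbb R^k$-valued fields, tends to $\nu$ as $C\to\infty$. Hardy's inequality, (4.2) and $h\cdot\varphi=-\frac12|\varphi|^2$ then give $\mathcal E\ge\frac18\int\rho^{-2}|\varphi|^2-C\int\rho^{-2}|\varphi|^4$. Therefore
$$\int I(\varphi)\le C\mathcal E+C\int\rho^{-2}|\varphi|^4.$$

Fix a small $\delta>0$. Let $\tau$ be the largest radius with $\|\varphi\|_{B_\tau}\ge\delta$, or $\tau=0$ if there is none. On each dyadic annulus outside $B_\tau$, the bound $|\varphi|\le2$ and the Gagliardo–Nirenberg inequality give
$$\int\rho^{-2}|\varphi|^4\le C\int\rho^{-2}|\varphi|^{2+4/k}\le C\delta^{4/k}\int I(\varphi).$$
These terms can be absorbed, and we obtain
$$\int I(\varphi)\le C(\mathcal E+\tau^{k-2}).$$

It remains to show that $\tau^{k-2}\le C\mathcal E$. If this fails, rescaling gives maps $V_j=h+\varphi_j$ with $\tau=1$ and $\mathcal E\to0$. A subsequence converges weakly in $H^1_{\rm loc}$ to a sphere-valued map $V$ with
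$$\|V-h\|_{B_1}=\delta,\qquad\int\rho^{-2}|V-h|^2<\infty. \tag{A.2}$$

We now use Lin's null Lagrangian [16]. For a unit vector field $V$, let
$$\mathcal D(V):=|\nabla V|^2-\frac{(\operatorname{div}V)^2-\operatorname{tr}\big((\nabla V)^2\big)}{k-2},\qquad a:=\frac{\operatorname{div}V}{k-1}.$$
Let $G_0$ and $G_1$ be the trace-free symmetric part and the antisymmetric part of the restriction of $\nabla V$ to the hyperplane orthogonal to $V$. Then
$$(k-2)\mathcal D(V)=(k-1)|G_0|^2+(k-3)|G_1|^2+(k-2)|(V\cdot\nabla)V|^2.$$
In particular, $\mathcal D(V)\ge c\,|\nabla V-a(\mathrm{Id}-V\otimes V)|^2$. Since $\mathcal D(h)=0$ and the fraction above is a null Lagrangian, we have $\int\mathcal D(V_j)=\mathcal E\to0$. Passing to the limit,
$$\nabla V=a(\mathrm{Id}-V\otimes V). \tag{A.3}$$

Thus $\mathcal D(V)=0$, and the null Lagrangian shows that $V$ is locally minimising. By [22], $V$ is smooth off a closed set of codimension at least three, whose complement is connected. There, taking the divergence of (A.3) gives
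$$(k-2)\nabla a=-\big(V\cdot\nabla a+(k-1)a^2\big)V,\qquad\text{and hence}\qquad\nabla a=-a^2V.$$
So $a$ either vanishes identically or has no zero. In the first case $V$ is constant. In the second, $\nabla(V/a)=\mathrm{Id}$, so $V=\pm h(\cdot-p)$ for some $p$.

Since $|x|^{-4}$ is not integrable at infinity in $\mathbb R^k$, the second condition in (A.2) leaves only $V=h$. This contradicts the first condition. ∎
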